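\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\NN}{\mathbf N}
\newcommand{\RR}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Local smoothing in the Dunkl setting]{Local smoothing, Bochner--Riesz means\\ and restriction in the Dunkl setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be the Dunkl Laplacian of an arbitrary root system in $\RR^N$, $N\geq2$, with multiplicity $k\geq0$, measure $dw$ and homogeneous dimension $\NN$. We prove that Euclidean local smoothing in dimension $N$ implies sharp local smoothing for $e^{it\sqrt{-\Delta}}$ on $L^p(dw)$, with critical exponent $2\NN/(\NN-1)$. Together with the recent Euclidean theorems, our method gives the local smoothing, Bochner--Riesz and restriction conjectures for every Dunkl transform. The main tool is a pointwise estimate for the operator which converts the Fourier transform into the Dunkl transform. It also shows that the wave operators of the Calogero--Moser Hamiltonian are bounded on $L^p$, $1<p<\infty$.
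\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On $\RR^N$, $N\geq2$, consider the wave group $e^{it|D|}$, where $|D|=\sqrt{-\Delta_{\rm eucl}}$. For real $n>1$ put
\[
\delta_n(p)=\max\Big\{n\Big|\frac1p-\frac12\Big|-\frac12,\ 0\Big\}.
\]
Sogge \cite{Sogge} conjectured that, on average in time, a wave loses only slightly more than $\delta_N(q)$ derivatives in $L^q$. This was proved by Bourgain and Demeter \cite{BD} for $q\geq 2(N+1)/(N-1)$, by Guth, Wang and Zhang \cite{GWZ} for $N=2$, and in general in the recent preprint \cite[Theorem 1.1]{OAI} (see \cite{Wang} for an exposition).

\begin{theorem}[Euclidean local smoothing]\label{th:eucl}
Let $N\geq2$, $2\leq q<\infty$ and $s>\delta_N(q)$. Then for all Schwartz functions $f$,
\begin{equation}\label{eq:LS0}
\Big(\int_1^2\|e^{it|D|}f\|_{L^q}^q\,dt\Big)^{1/q}\leq C\|(1-\Delta_{\rm eucl})^{s/2}f\|_{L^q}.
\end{equation}
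\end{theorem}

Theorem \ref{th:eucl} implies the Bochner--Riesz conjecture \cite{Sogge}. By a theorem of Tao \cite{Tao}, it therefore implies Stein's restriction conjecture for the unit sphere $\mathbb S$ with surface measure $dS$:
\begin{equation}\label{eq:R0}
\Big\|\int_{\mathbb S}e^{i\ip{\cdot}{\xi}}g(\xi)\,dS(\xi)\Big\|_{L^q(\RR^N)}\leq C\|g\|_{L^q(\mathbb S)},\qquad q>\frac{2N}{N-1}.
\end{equation}
Our purpose is to carry all three results over to the Dunkl transform, for every finite reflection group and every multiplicity $k\geq0$.

In Dunkl's theory \cite{Dunkl}, partial derivatives are replaced by commuting differential-reflection operators. Lebesgue measure is replaced by a measure $dw$ of homogeneous dimension $\NN=N+2\gamma$, which need not be an integer. Euclidean theorems have usually been rebuilt in this setting one at a time, as Hejna \cite{Hejna} did for the Fefferman--Phong inequality and for Hardy spaces of Schr\"odinger operators. That paper points to two general obstacles. The operators are non-local, and convolution operators are hard to control on $L^p(dw)$ through the Dunkl translations. Heat kernel estimates get around these obstacles for operators of Calder\'on--Zygmund type, but they do not capture the oscillation behind \eqref{eq:LS0} and \eqref{eq:R0}.

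Let $\Delta$ be the Dunkl Laplacian. Our main result, Theorem \ref{th:main}, says the following.
\begin{itemize}
\item The estimate \eqref{eq:LS0} holds for $e^{it\sqrt{-\Delta}}$ on $L^p(dw)$ whenever $2\leq p<\infty$ and $s>\delta_\NN(p)$.
\item For $1<p<\infty$, $p\neq2$, the Bochner--Riesz operator $(1+\Delta)_+^\delta$ is bounded on $L^p(dw)$ if and only if $\delta>\delta_\NN(p)$. For $p>2$ the same is true of the maximal operator.
\item The Dunkl version of \eqref{eq:R0} holds on $L^p(dw)$ if and only if $p>2\NN/(\NN-1)$.
\end{itemize}
For $N\geq3$ these statements use the preprint \cite{OAI}, which we take as a black box. The case $N=2$ does not use it. Neither does Theorem \ref{th:transfer}, which converts sharp Euclidean local smoothing at an exponent $q$ into sharp Dunkl local smoothing at the exponent $q_*$ given by
\begin{equation}\label{eq:dict}
\frac1{q_*-2}=\frac1{q-2}+\gamma .
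\end{equation}

We make no use of translations of non-radial functions. In Part \ref{part:one} we study the unitary operator $U$ which converts the Fourier transform into the Dunkl transform. We dominate $Uf$ pointwise by directional maximal functions of finitely many Euclidean singular integrals of $f$ (Theorem \ref{th:pointwise}). This gives a transplantation theorem, whose rank one case goes back to Guy \cite{Guy} (see also \cite{NS}). Consequences for Schr\"odinger operators are collected in Section \ref{sec:schr}.

The proof starts from the first order system for the Dunkl kernel introduced by de Jeu \cite{deJeu}. This system was integrated asymptotically along regular rays by R\"osler and de Jeu \cite{RdJ}, and along singular rays by Langen \cite{Langen}. Chang, Li, Wen and Wu \cite{CLWW} used it to obtain size estimates which are uniform in both variables. Size estimates are not enough here. We need an exact formula which expresses the kernel through the kernel of a smaller root system, with classical symbols as coefficients (Proposition \ref{pr:expansion}). The model for it is the expansion of spherical functions along walls due to Trombi and Varadarajan \cite{TV}.

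Part \ref{part:two} contains the proof of the main result. Transplantation leads to Euclidean problems with a weight which is singular on the reflecting hyperplanes. We solve them by interpolating the Euclidean theorems with weighted $L^2$ estimates. The sharp $L^2$ weights turn the dimension $N$ exactly into $\NN$.

\section{Preliminaries}

\subsection{The Dunkl kernel and the Dunkl transform}
The facts in this subsection can be found in \cite{deJeu,Roesler}. Let $R\subset\RR^N$ be a reduced root system with $\|\alpha\|^2=2$ for $\alpha\in R$, and let $R_+$ be a positive subsystem. The reflections $\sigma_\alpha\x=\x-\ip\alpha\x\alpha$ generate a finite group $G$. Let $k\geq0$ be a $G$-invariant function on $R$. Deleting the roots with $k(\alpha)=0$ does not change the Dunkl transform, so we assume $k>0$. The Euclidean case is then $R=\emptyset$. We put
\[
h(\x)=\prod_{\alpha\in R_+}|\ip\alpha\x|^{k(\alpha)},\quad dw=h^2\,d\x,\quad \gamma=\sum_{\alpha\in R_+}k(\alpha),\quad \NN=N+2\gamma .
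\]
Let $\rho(\x)=\min_{\alpha\in R}|\ip\alpha\x|$. A point is \emph{regular} if it is orthogonal to no root. The Dunkl operators and the Dunkl Laplacian are
\[
T_vf(\x)=\partial_vf(\x)+\sum_{\alpha\in R_+}k(\alpha)\ip\alpha v\frac{f(\x)-f(\sigma_\alpha\x)}{\ip\alpha\x},\qquad \Delta=\sum_{j=1}^NT_{e_j}^2 .
\]

The Dunkl kernel $E$ is entire and symmetric on $\mathbb C^N\times\mathbb C^N$. It satisfies $E(\x,0)=1$, $E(g\x,g\y)=E(\x,\y)$ for $g\in G$, and $E(z\x,\y)=E(\x,z\y)$ for $z\in\mathbb C$. With $\partial_v$ acting on $\xi$, its defining equation reads
\begin{equation}\label{eq:system}
\begin{split}
\partial_vE(\x,i\xi)={}&i\ip\x vE(\x,i\xi)\\
&-\sum_{\alpha\in R_+,\ \ip\alpha v\neq0}k(\alpha)\frac{\ip\alpha v}{\ip\alpha\xi}\big(E(\x,i\xi)-E(\sigma_\alpha\x,i\xi)\big),
\end{split}
\end{equation}
wherever the denominators do not vanish. By R\"osler's theorem \cite{Roesler99},
\begin{equation}\label{eq:Roesler}
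E(\x,i\xi)=\int e^{i\ip\x\y}\,d\pi_\xi(\y),
\end{equation}
where $\pi_\xi$ is a probability measure supported in $\{\|\y\|\leq\|\xi\|\}$. We shall work with the normalized kernel
\[
\Phi(\x,\xi)=h(\x)h(\xi)E(\x,i\xi).
\]
The next statement is an immediate consequence of \cite[Theorem 1]{RdJ}.

\begin{theorem}[R\"osler--de Jeu]\label{th:RdJ}
There is $\nu\in(0,\infty)$ such that for all regular $\x,\xi$ we have $\lim_{\tau\to\infty}\sum_{g\in G}|\Phi(g\x,\tau\xi)|^2=\nu$.
\end{theorem}

The Dunkl transform
\[
\mathcal Ff(\xi)=c_k^{-1}\int E(\x,-i\xi)f(\x)\,dw(\x),\qquad c_k=\int e^{-\|\x\|^2/2}\,dw(\x),
\]
is unitary on $L^2(dw)$ and is an automorphism of the Schwartz space. Its inverse has the kernel $c_k^{-1}E(\x,i\xi)$. We write $\widehat f$ for the unitary Euclidean Fourier transform, $m(D)f=(m\widehat f\,)^\vee$, and $\mathcal T_mf=\mathcal F^{-1}(m\mathcal Ff)$. We also put $P=\sqrt{-\Delta}$, so that $F(P)=\mathcal T_m$ for $m(\xi)=F(\|\xi\|)$.

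\subsection{Radial multipliers}
We use the following results of Thangavelu and Xu \cite[Sections 2, 4 and 6]{TX}.

\begin{fact}\label{fact:radial}
If $m(\xi)=F(\|\xi\|)$ is in $L^1(dw)$, then
\begin{equation}\label{eq:Hankel}
\mathcal F^{-1}m(\x)=\int_0^\infty F(r)\frac{J_{\NN/2-1}(r\|\x\|)}{(r\|\x\|)^{\NN/2-1}}\,r^{\NN-1}\,dr .
\end{equation}
If $m$ is a radial Schwartz function, then $\mathcal T_{m(\cdot/\tau)}$ has norm at most $C\|\mathcal F^{-1}m\|_{L^1(dw)}$ on $L^p(dw)$ for all $1\leq p\leq\infty$ and $\tau>0$. Moreover, $f\mapsto\sup_{\tau>0}|\mathcal T_{m(\cdot/\tau)}f|$ is bounded on $L^p(dw)$ for $p>1$.
\end{fact}

\subsection{Maximal functions and weights}
For a Borel function $f$ let
\[
M_\alpha f(\x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(\x+t\alpha)|\,dt,
\]
\[
\M f(\x)=\max_{g\in G}\Big(|f(g\x)|+\sum_{\alpha\in R_+}M_\alpha f(g\x)\Big).
\]
The operator $\M$ is monotone and subadditive, and $\M f$ is a $G$-invariant majorant of $|f|$. If $R$ spans $\RR^N$, every ball lies in a comparable parallelepiped with edges parallel to roots. In that case the Hardy--Littlewood maximal function of $f$ is everywhere at most $C\M^Nf$, where $\M^N$ is the $N$-th iterate.

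Let $\mathfrak S$ be the set of finite products, including the empty one, of functions $\xi\mapsto\zeta(\xi_Y)$. Here $Y\neq\{0\}$ is a subspace spanned by roots, $\xi_Y$ is the orthogonal projection of $\xi$ onto $Y$, and $\zeta\in C^\infty(Y\setminus\{0\})$ is homogeneous of degree $0$. Elements of $\mathfrak S$ are bounded, and they are smooth at regular points.

For $1<p<\infty$ let $A_p^R$ be the class of $G$-invariant weights $\omega$ such that the functions $t\mapsto\omega(\x+t\alpha)$, for $\alpha\in R$ and almost every $\x$, are Muckenhoupt $A_p(\RR)$ weights with uniformly bounded constants. We write $L^p(\omega)=L^p(\omega\,d\x)$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[\rm(a)]
\item If $\omega\in A_p^R$, then $\omega^{1-p'}\in A_{p'}^R$, and the operators $\M$ and $\mu(D)$, $\mu\in\mathfrak S$, are bounded on $L^p(\omega)$.
\item If $-1<a\gamma<p-1$, then $h^a\in A_p^R$. If $0\leq a<1$, then $(1+\|\x\|)^{-a}\in A_2^R$.
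\end{enumerate}
\end{lemma}

\begin{proof}
We use the classical theory of weights \cite[Chapter 7]{Grafakos}. In (a), the first claim and the boundedness of $\M$ follow from the one-dimensional theory and Fubini's theorem. Let $Y$ be spanned by roots. On almost every translate of $Y$, the operators $M_\alpha$ with $\alpha\in Y$ are uniformly bounded with respect to $\omega$. Hence so is the Hardy--Littlewood operator of $Y$. Thus the restrictions of $\omega$ to these translates are uniformly in $A_p(Y)$. The Coifman--Fefferman theorem then applies to $\zeta(D)$ on each translate.

On a line, $h^a$ is a geometric mean, with exponents $k(\alpha)/\gamma$, of constants and functions $c|t-t_0|^{a\gamma}$. So H\"older's inequality gives the first part of (b). On a line, $(1+\|\x\|)^{-a}$ is comparable to $\min(c,|t-t_0|^{-a})$, which is in $A_1(\RR)$ uniformly in $c$ and $t_0$.
\end{proof}

We shall also use the Stein--Weiss theorem \cite{SW}. Suppose that a linear operator maps $L^{p_j}(\omega_j)$ to $L^{p_j}(\widetilde\omega_j)$ with norm $C_j$, $j=0,1$, on arbitrary $\sigma$-finite measure spaces. Then it maps $L^p(\omega)$ to $L^p(\widetilde\omega)$ with norm at most $C_0^{1-\theta}C_1^\theta$, where
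\[
\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1},\qquad \omega^{1/p}=\omega_0^{(1-\theta)/p_0}\omega_1^{\theta/p_1},
\]
and $\widetilde\omega$ is defined in the same way. By iteration, weighted $L^2$ bounds pass to geometric means of finitely many weights.

\part{Transplantation}\label{part:one}

\section{The Dunkl kernel near a given direction}\label{sec:kernel}

In this section $R\neq\emptyset$ and $\lambda$ is a fixed unit vector, on which constants may depend. Let $R_\lambda=R\cap\lambda^\perp$. The subscript $\lambda$ marks objects attached to the root system $R_\lambda$ in $\RR^N$ and the restriction of $k$, such as $G_\lambda$, $h_\lambda$, $E_\lambda$, $\Phi_\lambda$ and $\nu_\lambda$. Put $\widetilde h=h/h_\lambda$, the product over the remaining positive roots.

Choose $0<\varepsilon<1/4$ with $4\sqrt2\,\varepsilon\leq|\ip\alpha\lambda|$ for all $\alpha\in R\setminus R_\lambda$. Define the open cone
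\[
\Gamma=\Gamma(\lambda)=\bigcup_{r>0}B(r\lambda,\varepsilon r).
\]
If $z\in\mathbb C^N$, $\|z-r\lambda\|<2\varepsilon r$ and $s\geq0$, then
\begin{equation}\label{eq:cone}
|\ip\alpha{z+s\lambda}|\geq\tfrac12|\ip\alpha\lambda|(r+s)\qquad\text{for }\alpha\in R\setminus R_\lambda .
\end{equation}
For these roots and $\xi\in\Gamma$, the numbers $\ip\alpha\xi$ and $\ip\alpha\lambda$ have the same sign.

\begin{lemma}\label{lem:factor}
For all $\x\in\RR^N$, regular $\xi\in\Gamma$ and $s>0$ we have
\begin{multline*}
\sum_{g\in G}\big|E(g\x,i(s\lambda+\xi))-E(g\x,is\lambda)E_\lambda(g\x,i\xi)\big|^2\\
\leq C\frac{\|\xi\|^2}{s^2}\sum_{g\in G}|E(g\x,is\lambda)|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
For $0\leq t\leq1$ define vectors in $\mathbb C^G$ by
\[
X_g(t)=E(g\x,i(s\lambda+t\xi)),\qquad Z_g(t)=E(g\x,is\lambda)E_\lambda(g\x,it\xi).
\]
Let $\Xi$ be the real diagonal matrix with entries $\ip{g\x}\xi$. Let $\Pi_\alpha$ be the positive semidefinite matrix given by $(\Pi_\alpha X)_g=X_g-X_{\sigma_\alpha g}$. For $t>0$ put
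\[
\beta_\alpha(t)=\frac{k(\alpha)\ip\alpha\xi}{\ip\alpha{s\lambda+t\xi}}.
\]
This equals $k(\alpha)/t$ if $\alpha\in R_\lambda$, and lies in $[0,C\|\xi\|/s]$ otherwise. Since $E(\sigma_\alpha g\x,is\lambda)=E(g\x,is\lambda)$ for $\alpha\in R_\lambda$, equation \eqref{eq:system} for $E$ and for $E_\lambda$ gives
\[
X'=i\Xi X-\sum_{\alpha\in R_+}\beta_\alpha\Pi_\alpha X,\qquad Z'=i\Xi Z-\sum_{\alpha\in R_+\cap R_\lambda}\beta_\alpha\Pi_\alpha Z .
\]
The first equation shows that $\|X(t)\|\leq\|X(0)\|$. Subtracting the equations and dropping non-positive terms, we get
\[
\frac d{dt}\|X-Z\|^2\leq C\frac{\|\xi\|}s\|X(0)\|\,\|X-Z\| .
\]
Both vectors are continuous at $t=0$ and agree there. Hence $\|X(1)-Z(1)\|\leq C\|\xi\|s^{-1}\|X(0)\|$.
\end{proof}

Fix a regular $\x$. For $z$ and $s$ as in \eqref{eq:cone} put $b_\alpha(s,z)=\ip\alpha\lambda/\ip\alpha{z+s\lambda}$. Define a matrix $\mathbf B(s,z)$ on $\mathbb C^G$ by
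\[
(\mathbf BX)_g=\sum_{\alpha\in R_+\setminus R_\lambda}k(\alpha)\,b_\alpha(s,z)\,e^{-is\ip\alpha{g\x}\ip\alpha\lambda}X_{\sigma_\alpha g}.
\]
Let $\mathbf W(s,z)$ solve $\partial_s\mathbf W=-\mathbf W\mathbf B$ with $\mathbf W(0,z)=I$. The integration by parts in the next proof is the Levinson--Wintner argument used in \cite{RdJ,Langen}. The additional observation is that $z$ does not enter the phases, so it may be taken complex.

\begin{lemma}\label{lem:ode}
For $\xi\in\Gamma$ the limit $\mathbf W_\infty(\xi)=\lim_{s\to\infty}\mathbf W(s,\xi)$ exists, is invertible, and is smooth in $\xi$. For every $\eta>0$ and every multi-index $\beta$ there is $C_{\beta,\eta}$, independent of $\x$, such that
\[
\|\partial_\xi^\beta(\mathbf W_\infty(\xi)-I)\|\leq C_{\beta,\eta}\,\rho(\x)^{-1}\|\xi\|^{-1-|\beta|}\qquad\text{if }\rho(\x)\|\xi\|\geq\eta .
\]
\end{lemma}

\begin{proof}
Fix $r>0$, let $\|z-r\lambda\|<2\varepsilon r$, and write $\rho=\rho(\x)$. By \eqref{eq:cone} we have $|b_\alpha|\leq2/(r+s)$, and clearly $\partial_sb_\alpha=-b_\alpha^2$. The frequencies $\ip\alpha{g\x}\ip\alpha\lambda$ have modulus at least $\varepsilon\rho$. So the improper integral $\mathbf Q(s)=\int_s^\infty\mathbf B(t,z)\,dt$ converges, and
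\[
\|\mathbf B(s,z)\|\leq\frac{C_1}{r+s},\qquad\|\mathbf Q(s)\|\leq\frac{C_1}{\rho(r+s)} .
\]
Since $\mathbf W'=\mathbf W\mathbf Q'$, integration by parts gives, for $s\geq s_0\geq0$,
\begin{equation}\label{eq:ibp}
\begin{split}
\|\mathbf W(s)-\mathbf W(s_0)\|&=\Big\|[\mathbf W\mathbf Q]_{s_0}^s+\int_{s_0}^s\mathbf W\mathbf B\mathbf Q\,dt\Big\|\\
&\leq\frac{C_2}{\rho(r+s_0)}\max_{[s_0,s]}\|\mathbf W\| .
\end{split}
\end{equation}
For $s_0=2C_2/\rho$ this yields $\sup_{s\geq s_0}\|\mathbf W(s)\|\leq2\|\mathbf W(s_0)\|$. On $[0,s_0]$ we use Gronwall's inequality, which gives $\|\mathbf W(s)\|\leq(1+s/r)^{C_1}$. Thus
\[
\sup_{s\geq0}\|\mathbf W(s)\|\leq K:=2\Big(1+\frac{2C_2}{\rho r}\Big)^{C_1}.
\]

Now \eqref{eq:ibp} shows that $\mathbf W(s,z)$ converges as $s\to\infty$, uniformly in $z$. The limit is therefore holomorphic. Taking $s_0=0$ gives $\|\mathbf W_\infty(z)-I\|\leq C_2K/(\rho r)$. Cauchy's estimates give the required bounds on $B(r\lambda,\varepsilon r)$, where $\|\xi\|\sim r$. Finally, $\mathbf B$ has zero diagonal, so $\det\mathbf W_\infty=1$.
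\end{proof}

\begin{proposition}\label{pr:expansion}
There are a bounded function $c$ on the set of regular points and, for each regular $\x$, functions $a_g(\x,\cdot)\in C^\infty(\Gamma)$, $g\in G$, such that
\begin{equation}\label{eq:expansion}
\Phi(\x,\xi)=c(\x)\Phi_\lambda(\x,\xi)+\sum_{g\in G}a_g(\x,\xi)\Phi_\lambda(g\x,\xi)
\end{equation}
for all regular $\xi\in\Gamma$. For every $\eta>0$ and every $\beta$,
\begin{equation}\label{eq:symbol}
|\partial_\xi^\beta a_g(\x,\xi)|\leq C_{\beta,\eta}\,\rho(\x)^{-1}\|\xi\|^{-1-|\beta|}\qquad\text{if }\xi\in\Gamma,\ \rho(\x)\|\xi\|\geq\eta .
\end{equation}
\end{proposition}

\begin{proof}
For $\xi\in\Gamma$, not necessarily regular, put
\[
F_g(s)=e^{-is\ip{g\x}\lambda}\,\widetilde h(\xi+s\lambda)\,E(g\x,i(\xi+s\lambda)).
\]
The logarithmic derivative of $\widetilde h(\xi+s\lambda)$ is $\sum_{\alpha\in R_+\setminus R_\lambda}k(\alpha)b_\alpha(s,\xi)$. Also $g\x-\sigma_\alpha g\x=\ip\alpha{g\x}\alpha$. So \eqref{eq:system} with $v=\lambda$ says that $F'=\mathbf BF$. Consequently $\mathbf WF$ is constant. By Lemma \ref{lem:ode} the limit $F(\infty)$ exists, and $F(0)=\mathbf W_\infty(\xi)F(\infty)$.

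Taking $\xi=\lambda$, we see that
\[
\ell(\y)=\lim_{s\to\infty}e^{-is\ip\y\lambda}\,\widetilde h(s\lambda)E(\y,is\lambda)
\]
exists for every regular $\y$. The function $c=\widetilde h\,\ell$ is $G_\lambda$-invariant.

Now let $\xi\in\Gamma$ be regular. Multiply the inequality of Lemma \ref{lem:factor} by $\widetilde h(s\lambda)^2$ and let $s\to\infty$. The right side tends to $0$, and $\widetilde h(\xi+s\lambda)/\widetilde h(s\lambda)\to1$. Hence $F_g(\infty)=\ell(g\x)E_\lambda(g\x,i\xi)$. Multiplying $F(0)=\mathbf W_\infty(\xi)F(\infty)$ by $h(\x)h_\lambda(\xi)$ and using $h(\x)=\widetilde h(g\x)h_\lambda(g\x)$, we obtain
\begin{equation}\label{eq:vector}
\big(\Phi(g\x,\xi)\big)_{g\in G}=\mathbf W_\infty(\xi)\big(c(g\x)\Phi_\lambda(g\x,\xi)\big)_{g\in G}.
\end{equation}
In particular, for $\tau>0$,
\[
|c(\x)|^2\sum_{g\in G_\lambda}|\Phi_\lambda(g\x,\tau\xi)|^2\leq\|\mathbf W_\infty(\tau\xi)^{-1}\|^2\sum_{g\in G}|\Phi(g\x,\tau\xi)|^2 .
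\]
Let $\tau\to\infty$. Then $\mathbf W_\infty(\tau\xi)\to I$, and Theorem \ref{th:RdJ} for $R_\lambda$ and $R$ gives $|c(\x)|^2\leq\nu/\nu_\lambda$.

The component of \eqref{eq:vector} at the identity $e\in G$ is \eqref{eq:expansion}, with $a_g(\x,\xi)=(\mathbf W_\infty(\xi)-I)_{e,g}\,c(g\x)$. Lemma \ref{lem:ode} gives \eqref{eq:symbol}.
\end{proof}

\section{The pointwise estimate}

Define unitary operators $\Theta:L^2(dw)\to L^2(d\x)$ and $U:L^2(d\x)\to L^2(d\x)$ by
\[
\Theta f=(h\,\mathcal Ff)^\vee,\qquad Uf=h\,\Theta^{-1}f .
\]
Then $\Theta\mathcal T_m=m(D)\Theta$ for every bounded $m$. Let $\mathcal D$ be the space of functions whose Fourier transforms are smooth and compactly supported in the set of regular points. For $f\in\mathcal D$ we have
\begin{equation}\label{eq:U}
Uf(\x)=c_k^{-1}\int\Phi(\x,\xi)\widehat f(\xi)\,d\xi .
\end{equation}

\begin{theorem}\label{th:pointwise}
There are $C>0$, $n\in\mathbb N$ and finitely many $\mu_j\in\mathfrak S$ such that
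\begin{equation}\label{eq:pointwise}
|Uf(\x)|\leq C\sum_j\M^n(\mu_j(D)f)(\x)
\end{equation}
for all $f\in\mathcal D$ and all regular $\x$. For $f\in L^2(d\x)$ the inequality holds almost everywhere.
\end{theorem}

The bound \eqref{eq:symbol} is useful only when $\x$ is at least a fixed fraction of a wavelength away from the walls. The remaining points are handled by a lemma of Plancherel--P\'olya type. Put $\kappa=\min_{\alpha\in R}k(\alpha)>0$.

\begin{lemma}\label{lem:sampling}
Suppose that $R$ spans $\RR^N$. There are $\eta\in(0,1)$ and $C>0$ with the following property. If $l\in\mathbb Z$, $f\in\mathcal D$, $\widehat f$ is supported in $\{\|\xi\|\leq2^{l+1}\}$, and $2^l\rho(\x)\leq1$, then
\[
|Uf(\x)|\leq C(2^l\rho(\x))^\kappa\,\M^N\big(\chi_{\{2^l\rho\geq\eta\}}Uf\big)(\x).
\]
\end{lemma}

\begin{proof}
Since $U$ commutes with dilations, we may take $l=0$. By \eqref{eq:U} and \eqref{eq:Roesler}, $Uf=hu$, where $u$ is the Fourier transform of a finite measure supported in $\{\|\xi\|\leq2\}$. Thus $u$ is bounded, and $u=u*\phi$ (Euclidean convolution) for a fixed Schwartz function $\phi$.

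Let $\varpi(\y)=(1+\|\x-\y\|)^{-N-1-\gamma}$ and $I=\int\varpi|u|\,d\y<\infty$. We have $\varpi(\y)\leq\varpi(\y')(1+\|\y-\y'\|)^{N+1+\gamma}$ and $\|\nabla\varpi\|\leq C\varpi$. So the identity $u=u*\phi$ gives
\[
|u(\x)|\leq CI,\qquad\int\|\nabla(\varpi u)\|\,d\y\leq CI .
\]
On a line parallel to $\alpha$, the supremum of $|\varpi u|$ is at most the integral of $\|\nabla(\varpi u)\|$ over that line. Therefore the slab $\{|\ip\alpha\y|<\eta\}$ contributes at most $C\eta I$ to $I$. Fix $\eta$ so small that all the slabs together contribute at most $I/2$. Then
\[
|Uf(\x)|\leq C\int_{\{\rho\geq\eta\}}\frac{h(\x)}{h(\y)}\,\varpi(\y)\,|Uf(\y)|\,d\y .
\]
If $\rho(\y)\geq\eta$, the ratio $|\ip\alpha\x|/|\ip\alpha\y|$ is at most $1+\sqrt2\|\x-\y\|/\eta$ for every root. For a root which realizes $\rho(\x)$, it is at most $\rho(\x)/\eta$. Hence $h(\x)/h(\y)\leq C\rho(\x)^\kappa(1+\|\x-\y\|)^\gamma$. The remaining integral, against $(1+\|\x-\y\|)^{-N-1}$, is controlled by the Hardy--Littlewood maximal function.
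\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pointwise}]
The last assertion follows from the first, because $\mathcal D$ is dense in $L^2$ and both sides of \eqref{eq:pointwise} are continuous maps of $L^2$ into itself.

We argue by induction on the dimension of $Y=\operatorname{span}R$. If $R=\emptyset$, then $U=I$. In general $E$ is the product of the Dunkl kernel on $Y$ and the exponential on $Y^\perp$. So $U$, $\M$ and $\mu(D)$ act separately on each translate of $Y$, and we may assume $Y=\RR^N$.

Finitely many cones $\Gamma(\lambda)$ cover $\RR^N\setminus\{0\}$. Take a smooth partition of unity on the sphere subordinate to them, and extend it homogeneously of degree $0$. Its elements belong to $\mathfrak S$. It suffices to estimate $Uu$ for $u=\zeta(D)f$, where $\zeta$ is one of these elements, supported in $\Gamma=\Gamma(\lambda)$. Let $\zeta_1$ be another smooth function of degree $0$ supported in $\Gamma$, with $\zeta_1\zeta=\zeta$.

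The system $R_\lambda$ has smaller rank. Moreover, $\mathcal D\subset\mathcal D_\lambda$, $\mathfrak S_\lambda\subset\mathfrak S$ and $\M_\lambda\leq\M$. So there are $n$ and $\mu_j\in\mathfrak S$ such that $|U_\lambda v|\leq C\sum_j\M^n(\mu_j(D)v)$ at regular points, for all $v\in\mathcal D$. Put
\[
\mathcal G=\sum_j\M^{n+N}(\mu_j(D)u).
\]
Then $|U_\lambda u|\leq C\mathcal G$. Suppose that $b\in C_c^\infty(B(0,2^{l+2}))$ satisfies $|\partial^\beta b|\leq A2^{-l|\beta|}$ for $|\beta|\leq N+1$. Then $|b(D)v|\leq CA\M^Nv$. Since $b(D)$ commutes with $\mu_j(D)$, we get
\begin{equation}\label{eq:bump}
|U_\lambda b(D)u(g\x)|\leq CA\,\mathcal G(\x)\qquad\text{for regular $\x$ and all }g\in G .
\end{equation}

Let $\varphi\in C_c^\infty(B(0,2))$ be equal to $1$ on $B(0,1)$. Put $\psi_l(\xi)=\varphi(2^{-l}\xi)-\varphi(2^{1-l}\xi)$ and $u_l=\psi_l(D)u$. Then $u=\sum_lu_l$, and the sum is finite. Let $\eta$ be as in Lemma \ref{lem:sampling}.

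Suppose that $2^l\rho(\x)\geq\eta$. Insert \eqref{eq:expansion} into \eqref{eq:U}. For this fixed $\x$, apply \eqref{eq:bump} to $b=a_g(\x,\cdot)\zeta_1\psi_l$. By \eqref{eq:symbol} we may take $A=C(2^l\rho(\x))^{-1}$. With the bounded function $c_*=(c_{k,\lambda}/c_k)\,c$, this gives
\begin{equation}\label{eq:high}
|Uu_l(\x)-c_*(\x)U_\lambda u_l(\x)|\leq C(2^l\rho(\x))^{-1}\mathcal G(\x).
\end{equation}
Together with \eqref{eq:bump} for $b=\psi_l$, this shows that
\begin{equation}\label{eq:good}
\chi_{\{2^l\rho\geq\eta\}}|Uu_l|\leq C\mathcal G\qquad\text{on }\RR^N .
\end{equation}

Now fix a regular $\x$, and let $l_0$ be the least integer with $2^{l_0}\rho(\x)\geq\eta$. We have $\sum_{l\geq l_0}u_l=u-\varphi(2^{1-l_0}D)u$. Summing \eqref{eq:high} and using \eqref{eq:bump}, we get
\[
\Big|\sum_{l\geq l_0}Uu_l(\x)\Big|\leq C|U_\lambda u(\x)|+C|U_\lambda\varphi(2^{1-l_0}D)u(\x)|+C\mathcal G(\x)\leq C'\mathcal G(\x).
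\]
By Lemma \ref{lem:sampling} and \eqref{eq:good},
\[
\sum_{l<l_0}|Uu_l(\x)|\leq C\sum_{l<l_0}(2^l\rho(\x))^\kappa\M^N\mathcal G(\x)\leq C'\M^N\mathcal G(\x).
\]
Thus $|Uu(\x)|\leq C\sum_j\M^{n+2N}((\mu_j\zeta)(D)f)(\x)$. Since $\mu_j\zeta\in\mathfrak S$, the induction is complete.
\end{proof}

\begin{corollary}\label{cor:transplant}
Let $1<p<\infty$ and $\omega\in A_p^R$. Then $\|Uf\|_{L^p(\omega)}\sim\|f\|_{L^p(\omega)}$ for $f\in L^2(d\x)$. In particular, for $f\in L^2(dw)$,
\begin{equation}\label{eq:transplant}
\|f\|_{L^p(dw)}\sim\|\Theta f\|_{L^p(h^{2-p})}\qquad\text{if }\ \Big|\frac1p-\frac12\Big|<\frac1{4\gamma+2}.
\end{equation}
\end{corollary}

\begin{proof}
Theorem \ref{th:pointwise} and Lemma \ref{lem:weights} show that $U$ is bounded on $L^p(\omega)$ and on $L^{p'}(\omega^{1-p'})$. By duality, $U^{-1}=U^*$ is bounded on $L^p(\omega)$. The condition in \eqref{eq:transplant} is equivalent to $-1<(2-p)\gamma<p-1$, so it gives $h^{2-p}\in A_p^R$. It remains to note that $U\Theta f=hf$ and $\|hf\|_{L^p(h^{2-p})}=\|f\|_{L^p(dw)}$.
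\end{proof}

For $p\geq2$ the condition in \eqref{eq:transplant} reads $\gamma(p-2)<1$.

\section{Consequences for Schr\"odinger operators}\label{sec:schr}

This section is not used in Part \ref{part:two}. Let $H_0=-\Delta_{\rm eucl}$ and $H=-h\Delta h^{-1}=UH_0U^{-1}$. At regular points,
\[
Hf(\x)=-\Delta_{\rm eucl}f(\x)+\sum_{\alpha\in R_+}\frac{2k(\alpha)}{\ip\alpha\x^2}\big(k(\alpha)f(\x)-f(\sigma_\alpha\x)\big),
\]
see \cite{Roesler}. This is the Calogero--Moser Hamiltonian. For the symmetric group and symmetric $f$, its potential is the $N$-body interaction $2k(k-1)\sum_{i<j}(x_i-x_j)^{-2}$. For $L^p$ bounds on wave operators of scaling critical potentials with a point singularity, see \cite{DGZ}.

\begin{theorem}
\begin{enumerate}[\rm(a)]
\item The strong limits of $e^{itH}e^{-itH_0}$ as $t\to\pm\infty$ are $e^{\pm i\pi\gamma/2}U$. These wave operators and their inverses are bounded on $L^p(d\x)$ for $1<p<\infty$.
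\item Let $V,V_1\in A_2^R$, and let $\mathfrak a\geq0$ be measurable. The Fefferman--Phong type inequality
\[
\int V_1|f|^2\,dw\leq C\Big(\int\mathfrak a\,|\mathcal Ff|^2\,dw+\int V|f|^2\,dw\Big),\qquad f\in L^2(dw),
\]
holds for some $C$ if and only if it holds for some $C$ with $d\x$ and $\widehat f$ in place of $dw$ and $\mathcal Ff$.
\item Let $N\geq2$ and $s>\frac N{2(N+1)}$. For every ball $B$,
\[
\Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^2(B,dw)}\leq C_B\|(1-\Delta)^{s/2}f\|_{L^2(dw)} .
\]
Hence $e^{it\Delta}f\to f$ almost everywhere as $t\to0^+$ whenever the right side is finite.
\end{enumerate}
\end{theorem}

Part (b) allows an arbitrary kinetic energy. It does not contain the inequality of \cite{Hejna}, where $\mathfrak a(\xi)=\|\xi\|^2$ but $V$ need not belong to $A_2^R$.

\begin{proof}
(a) Continuing the heat kernel \cite{Roesler} to imaginary time, one finds that the kernel of $e^{it\Delta}$ is
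\[
c_k^{-1}(2it)^{-\NN/2}e^{i(\|\x\|^2+\|\y\|^2)/(4t)}E(\x/(2t),-i\y).
\]
Let $\mathsf M_tf=e^{i\|\x\|^2/(4t)}f$ and $\mathsf D_tf(\x)=|2t|^{-N/2}f(\x/(2t))$. For $\pm t>0$ we get
\[
e^{-itH}=e^{\mp i\pi\NN/4}\,\mathsf M_t\mathsf D_t(h\mathcal Fh^{-1})\mathsf M_t .
\]
Combining this with the same formula for $R=\emptyset$ gives $e^{itH}e^{-itH_0}=e^{\pm i\pi\gamma/2}\mathsf M_t^{-1}U\mathsf M_t$. Both $\mathsf M_t$ and $\mathsf M_t^{-1}$ tend strongly to $I$. Now apply Corollary \ref{cor:transplant} with $\omega=1$.

(b) We have $\int\mathfrak a|\mathcal Ff|^2dw=\int\mathfrak a|\widehat{\Theta f}|^2d\xi$. By Corollary \ref{cor:transplant}, $\int V|f|^2dw\sim\int V|\Theta f|^2d\x$, and the same holds for $V_1$.

(c) We may assume $s<1/2$. Put $u^*=\sup_{0<t<1}|e^{-itH_0}u|$. By \cite{DGL,DZ}, $\|u^*\|_{L^2(B(0,1))}\leq C\|u\|_{H^s}$. Applied to $u(r\,\cdot)$, this gives $\|u^*\|_{L^2(B(0,r))}\leq Cr^s\|u\|_{H^s}$ for $r\geq1$. Hence $\|u^*\|_{L^2(\omega)}\leq C\|u\|_{H^s}$ for $\omega=(1+\|\x\|)^{-a}$ with $2s<a<1$. If $\Theta f\in\mathcal D$, Theorem \ref{th:pointwise} gives
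\[
h\sup_{0<t<1}|e^{it\Delta}f|\leq C\sum_j\M^n\big((\mu_j(D)\Theta f)^*\big).
\]
By Lemma \ref{lem:weights}, the $L^2(\omega)$ norm of the right side is at most
\[
C\|\Theta f\|_{H^s}=C\|(1-\Delta)^{s/2}f\|_{L^2(dw)}.
\]
Since $\mathcal D$ is dense in $H^s$, the usual limiting argument gives the general case, for the version of $e^{it\Delta}f(\x)$ which is continuous in $t$.
\end{proof}

\part{Local smoothing, Bochner--Riesz means and restriction}\label{part:two}

\section{Statement of the results}

\subsection{Background}
For radial functions the problems are one-dimensional; see Herz \cite{Herz} and M\"uller and Seeger \cite{MS}. For general functions and groups, Thangavelu and Xu \cite{TX} proved that the Bochner--Riesz means are bounded on every $L^p(dw)$ when $\delta>(\NN-1)/2$. Fixed-time estimates for the wave equation are due to Amri and Gaidi \cite{AG}, and multiplier theorems of H\"ormander type were proved in \cite{DH,CLWW}. For $G=\mathbb Z_2^N$, Dai and Ye \cite{DY} obtained restriction and sharp maximal Bochner--Riesz estimates in the Stein--Tomas range. For $N\geq2$ and $k\not\equiv0$ we know of no earlier result on the whole of $L^p(dw)$ which reaches the critical exponent $2\NN/(\NN-1)$.

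\subsection{The main theorems}
From now on $N\geq2$. The Bochner--Riesz means of order $\delta\geq0$ and the extension operator are
\[
\mathcal B_\tau^\delta=(1-\tau^{-2}P^2)_+^\delta,\qquad\mathcal Eg(\x)=\int_{\mathbb S}E(\x,i\xi)g(\xi)h(\xi)^2\,dS(\xi).
\]
We consider the following estimates for Schwartz functions $f$:
\begin{equation}\label{eq:LS}\tag{LS}
\Big(\int_1^2\|e^{itP}f\|_{L^p(dw)}^p\,dt\Big)^{1/p}\leq C\|(1-\Delta)^{s/2}f\|_{L^p(dw)},
\end{equation}
\begin{equation}\label{eq:BR}\tag{BR}
\Big\|\sup_{\tau>0}|\mathcal B_\tau^\delta f|\Big\|_{L^p(dw)}\leq C\|f\|_{L^p(dw)} .
\end{equation}

\begin{theorem}\label{th:transfer}
Let $\frac{2N}{N-1}\leq q<\infty$. Assume that \eqref{eq:LS0} holds for this $q$ and all $s>\delta_N(q)$, and define $q_*$ by \eqref{eq:dict}. Then \eqref{eq:LS} and \eqref{eq:BR} hold for $q_*\leq p<\infty$ and all $s,\delta>\delta_\NN(p)$.
\end{theorem}

For example, \cite{BD} alone gives the range $p\geq2+4/(\NN-1+2\gamma)$. When $\gamma>0$, this is already larger than the Stein--Tomas range $p\geq2+4/(\NN-1)$. The critical value $q=2N/(N-1)$ gives $q_*=2\NN/(\NN-1)$, and Theorem \ref{th:eucl} leads to our main result.

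\begin{theorem}\label{th:main}
For every root system in $\RR^N$, $N\geq2$, and every multiplicity $k\geq0$, the following hold.
\begin{enumerate}[\rm(a)]
\item The estimates \eqref{eq:LS} and \eqref{eq:BR} hold for $2\leq p<\infty$ and all $s,\delta>\delta_\NN(p)$. If $p>2\NN/(\NN-1)$, then \eqref{eq:LS} fails for $s<\delta_\NN(p)$.
\item Let $1<p<\infty$, $p\neq2$ and $\delta\geq0$. Then $\mathcal B_1^\delta$ is bounded on $L^p(dw)$ if and only if $\delta>\delta_\NN(p)$.
\item The operator $\mathcal E$ is bounded from $L^p(\mathbb S,h^2dS)$ to $L^p(dw)$ if and only if $p>2\NN/(\NN-1)$.
\end{enumerate}
\end{theorem}

We do not treat the endpoint $s=\delta_\NN(p)$ in \eqref{eq:LS}.

\section{Auxiliary lemmas}

For $\psi\in C_c^\infty(0,\infty)$ and $\Lambda\geq1$, let $\K_p(\Lambda)$ be the best constant in
\begin{equation}\label{eq:K}
\Big(\frac1\Lambda\int_{-\Lambda}^\Lambda\|e^{itP}\psi(P)f\|_{L^p(dw)}^p\,dt\Big)^{1/p}\leq\K_p(\Lambda)\|f\|_{L^p(dw)},
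\end{equation}
with the usual modification for $p=\infty$. Constants may depend on $\psi$. The first two lemmas repeat standard Euclidean arguments (cf.\ \cite{Sogge}), and they include the case $R=\emptyset$.

\begin{lemma}\label{lem:reduction}
Let $2\leq p<\infty$.
\begin{enumerate}[\rm(a)]
\item If \eqref{eq:LS} holds, then $\K_p(\Lambda)\leq C\Lambda^{\max(s,0)}$ for every $\psi$.
\item If $s_0\geq0$ and $\K_p(\Lambda)\leq C\Lambda^{s_0}$ for every $\psi$, then \eqref{eq:LS} and \eqref{eq:BR} hold for all $s,\delta>s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact \ref{fact:radial}, the operator $(1+P^2)^{\pm s/2}\psi(P/\Lambda)$ has norm $O(\Lambda^{\pm s})$ on $L^p(dw)$.

(a) Apply \eqref{eq:LS} to $\psi(P/\Lambda)f$ and rescale. This gives \eqref{eq:K} with constant $C\Lambda^s$ and with the integral taken over $[\Lambda,2\Lambda]$. Negative times follow by complex conjugation, and $|t|\leq1$ is covered by Fact \ref{fact:radial}. Now sum over dyadic time intervals.

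(b) Choose $\psi$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}r)^2=1$ for $r>0$. For $j\geq1$, rescaling shows that $e^{itP}\psi(2^{-j}P)^2(1+P^2)^{-s/2}$ has norm at most $C2^{-js}\K_p(2^{j+1})$ from $L^p(dw)$ to $L^p(\RR^N\times[1,2],dw\,dt)$. These bounds are summable. For $j\leq0$ write $e^{itP}=I+(e^{itP}-I)$. The terms with $I$ add up to a radial $C_c^\infty$ multiplier. The other terms have norms $O(2^j)$ by Fact \ref{fact:radial}. This proves \eqref{eq:LS}.

For \eqref{eq:BR}, write $(1-r^2)_+^\delta=F_0(r)+F(r)$ for $r\geq0$ by means of a smooth cutoff. Here $F_0(\|\xi\|)$ is in $C_c^\infty$, $F$ is supported in $[\frac12,1]$, and $|\widehat F(t)|\leq C(1+|t|)^{-1-\delta}$. Fact \ref{fact:radial} handles $F_0$. Now take $\psi=1$ on $[\frac12,2]$. Fourier inversion gives
\[
\sup_{1\leq\tau\leq2}|F(P/\tau)f|\leq C\int_{\RR}(1+|t|)^{-1-\delta}|e^{itP}\psi(P)f|\,dt .
\]
The $L^p(dw)$ norm of the right side is at most
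\[
C\sum_{j\geq0}2^{-j\delta}\K_p(2^j)\|f\|_{L^p(dw)}\leq C'\|f\|_{L^p(dw)}.
\]
The left side does not change if $f$ is replaced by $\psi(P)f$. Rescaling, we obtain
\[
\Big\|\sup_{\tau>0}|F(P/\tau)f|\Big\|_{L^p(dw)}^p\leq C\sum_{l\in\mathbb Z}\|\psi(2^{-l}P)f\|_{L^p(dw)}^p\leq C'\|f\|_{L^p(dw)}^p .
\]
The last step is interpolation between $p=2$ and $p=\infty$.
\end{proof}

\begin{lemma}\label{lem:infty}
We have $\K_2(\Lambda)\leq C$ and $\K_\infty(\Lambda)\leq C\Lambda^{(\NN-1)/2}$.
\end{lemma}

\begin{proof}
The first bound is Plancherel's theorem. For the second, take $F(r)=e^{itr}\psi(r)$ in \eqref{eq:Hankel}. The function $z^{1-\NN/2}J_{\NN/2-1}(z)$ is smooth. For large $z$ it equals $\sum_\pm e^{\pm iz}j_\pm(z)$, where $j_\pm$ are symbols of order $-(\NN-1)/2$. Integration by parts bounds \eqref{eq:Hankel} by
\[
C_L(1+\|\x\|)^{-(\NN-1)/2}\big(1+\big|\|\x\|-|t|\big|\big)^{-L}
\]
for every $L$. For large $L$ the $L^1(dw)$ norm of this function is at most $C(1+|t|)^{(\NN-1)/2}$, and Fact \ref{fact:radial} applies.
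\end{proof}

The next inequality goes back to Hirschman \cite{Hirschman} (see also \cite{RdF}). We include a short proof.

\begin{lemma}\label{lem:intervals}
Let $0<a<1$. For all disjoint intervals $I_n\subset\RR$ and all $u\in L^2(\RR)$,
\[
\sum_n\int_\RR|(\chi_{I_n}\widehat u\,)^\vee(y)|^2\frac{dy}{|y|^a}\leq C_a\int_\RR|u(y)|^2\frac{dy}{|y|^a}.
\]
\end{lemma}

\begin{proof}
For $g\in L^2(\RR)$ put
\[
[g]^2=\iint\frac{|g(\xi)-g(\xi')|^2}{|\xi-\xi'|^{1+a}}\,d\xi\,d\xi'=c_a\int|g^\vee(y)|^2|y|^a\,dy .
\]
By duality it suffices to show that $[\sum_n\chi_{I_n}g_n]^2\leq C\sum_n[g_n]^2$ for finitely many Schwartz functions $g_n$. The pairs $\xi,\xi'$ which lie in a common interval contribute at most $\sum_n[g_n]^2$. The other pairs contribute at most
\[
4\sum_n\int_{I_n}|g_n(\xi)|^2\int_{\RR\setminus I_n}\frac{d\xi'\,d\xi}{|\xi-\xi'|^{1+a}}\leq C\sum_n\int_{I_n}\frac{|g_n(\xi)|^2}{\operatorname{dist}(\xi,\partial I_n)^a}\,d\xi .
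\]
Now apply the fractional Hardy inequality $\int|g|^2|\xi-\xi_0|^{-a}d\xi\leq C_a[g]^2$, valid for $0<a<1$, at the endpoints of each $I_n$.
\end{proof}

\begin{lemma}\label{lem:L2}
Let $\gamma>0$ and $0<a<1$. There is $C$ such that for all $\Lambda\geq1$,
\[
\frac1\Lambda\int_{-\Lambda}^\Lambda\|e^{it|D|}\psi(|D|)f\|_{L^2(h^{-a/\gamma})}^2\,dt\leq C\|f\|_{L^2(h^{-a/\gamma})}^2 .
\]
\end{lemma}

\begin{proof}
The weight $h^{-a/\gamma}$ is a geometric mean of the weights $|\ip\alpha\x|^{-a}$. By the Stein--Weiss theorem and a rotation, it suffices to treat $\omega=|x_1|^{-a}$. Since $\omega\in A_2(\RR^N)$, the factor $\psi(|D|)$ is bounded on $L^2(\omega)$ and may be omitted. By scaling we may then take $\Lambda=1$. By density we may assume that $f$ is a Schwartz function.

Put $f_\tau=\chi_{[\tau,\tau+1)}(|D|)f$ for $\tau\in\RR$. For fixed $\tau$, the shells $\{\tau+n\leq\|\xi\|<\tau+n+1\}$, $n\in\mathbb Z$, are disjoint. Each of them meets a line parallel to $e_1$ in at most two intervals. Plancherel's theorem in $x_2,\dots,x_N$ and Lemma \ref{lem:intervals} give
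\[
\sum_n\|f_{\tau+n}\|_{L^2(\omega)}^2\leq C\|f\|_{L^2(\omega)}^2.
\]
Integrating over $0\leq\tau\leq1$, we get $\int_\RR\|f_\tau\|_{L^2(\omega)}^2\,d\tau\leq C\|f\|_{L^2(\omega)}^2$. Finally,
\[
\int_\RR e^{it\tau}f_\tau(\x)\,d\tau=\frac{1-e^{-it}}{it}\,e^{it|D|}f(\x).
\]
The fraction is bounded away from zero for $|t|\leq1$, so Plancherel's theorem in $\tau$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:transfer}}

If $\gamma=0$, the theorem follows from Lemma \ref{lem:reduction}. So let $\gamma>0$.

\subsection{The exponents}\label{sec:exponents}
For $2<q<\infty$ and $a>0$, define $p=p(q,a)\in(2,q)$ and $\theta\in(0,1)$ by
\[
\frac1{p-2}=\frac1{q-2}+\frac\gamma a,\qquad\frac1p=\frac{1-\theta}q+\frac\theta2 .
\]
Put $d_p=\frac12-\frac1p$. Since $1/d_p=2+4/(p-2)$, these equations say that $1/d_p=1/d_q+4\gamma/a$ and $d_p=(1-\theta)d_q$. Hence $\theta=4\gamma d_p/a$, and therefore
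\begin{equation}\label{eq:weight}
(h^{-a/\gamma})^{\theta/2}=(h^{2-p})^{1/p}.
\end{equation}
Thus interpolation between $L^q(d\x)$ and $L^2(h^{-a/\gamma})$ produces the space $L^p(h^{2-p})$ which appears in \eqref{eq:transplant}. If $a=1$ and $q\geq2N/(N-1)$, then $p=q_*$ and
\begin{equation}\label{eq:loss}
(1-\theta)\delta_N(q)=Nd_p-\frac{1-\theta}2=(N+2\gamma)d_p-\frac12=\delta_\NN(q_*).
\end{equation}

\subsection{The interpolation}
Let $q$ be as in the theorem, let $s>\delta_N(q)$ and $0<a<1$, and put $p=p(q,a)$. Consider the Euclidean operator $f\mapsto e^{it|D|}\psi(|D|)f$, with the measure $dt/\Lambda$ on $[-\Lambda,\Lambda]$.

By Lemma \ref{lem:reduction}(a) for $R=\emptyset$, its norm for the space $L^q(d\x)$ is $O(\Lambda^s)$. By Lemma \ref{lem:L2}, its norm for the space $L^2(h^{-a/\gamma})$ is $O(1)$. By the Stein--Weiss theorem and \eqref{eq:weight}, its norm for $L^p(h^{2-p})$ is $O(\Lambda^{(1-\theta)s})$.

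Since $\gamma(p-2)<a<1$, we may apply \eqref{eq:transplant} for each $t$, together with $\Theta e^{itP}\psi(P)=e^{it|D|}\psi(|D|)\Theta$. This gives
\begin{equation}\label{eq:Kpa}
\K_{p(q,a)}(\Lambda)\leq C\Lambda^{(1-\theta)s}.
\end{equation}

As $a\uparrow1$ and $s\downarrow\delta_N(q)$, we have $p(q,a)\uparrow q_*$. By \eqref{eq:loss}, the exponent in \eqref{eq:Kpa} tends to $\delta_\NN(q_*)$. On $[q_*,\infty]$ the function $\delta_\NN(p)$ is affine in $1/p$, and $\delta_\NN(\infty)=(\NN-1)/2$. Interpolating \eqref{eq:Kpa} with the bound for $\K_\infty$ in Lemma \ref{lem:infty}, we conclude that
\begin{equation}\label{eq:final}
\K_p(\Lambda)\leq C_{p,\epsilon}\,\Lambda^{\delta_\NN(p)+\epsilon}\qquad\text{for all }p\geq q_*,\ \epsilon>0 .
\end{equation}
Lemma \ref{lem:reduction}(b) completes the proof.\qed

\section{Proof of Theorem \ref{th:main}}

For $\gamma=0$ all the statements are known consequences of Theorem \ref{th:eucl} and \cite{Fefferman}. So let $\gamma>0$, and put $p_0=2\NN/(\NN-1)$. Since $N\geq2$, we have $\frac12-\frac1{p_0}=\frac1{2\NN}<\frac1{4\gamma+2}$. Hence \eqref{eq:transplant} holds in a neighborhood of $[p_0',p_0]$.

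\subsection{The estimates in (a) and (b)}
By Theorem \ref{th:eucl}, the bound \eqref{eq:final} holds with $q_*=p_0$. Since $\delta_\NN(p_0)=0$, interpolation with $\K_2\leq C$ extends it to all $p\geq2$. Lemma \ref{lem:reduction}(b) gives \eqref{eq:LS} and \eqref{eq:BR}. The sufficiency in (b) follows from \eqref{eq:BR} and duality.

\subsection{The necessary conditions}
Suppose that $\mathcal B_1^\delta$ is bounded on $L^p(dw)$, $p\neq2$. By duality we may take $p<2$. Let $f$ be a Schwartz function with $\mathcal Ff=1$ on the unit ball. By \eqref{eq:Hankel} and Sonine's integral,
\[
\mathcal B_1^\delta f(\x)=c\,\|\x\|^{-\NN/2-\delta}J_{\NN/2+\delta}(\|\x\|),\qquad c>0 .
\]
This belongs to $L^p(dw)$ only if $\delta>\NN(\frac1p-\frac12)-\frac12$.

It remains to exclude the case $\delta=0$, $p_0'<p<2$. In that case \eqref{eq:transplant} shows that the Euclidean ball multiplier is bounded on $L^p(h^{2-p})$. Apply this to $u(\cdot-tv)$, where $u\in C_c^\infty$ and $v$ is regular, and let $t\to\infty$. We have $h(\x+tv)/h(tv)\to1$ locally uniformly. By Fatou's lemma, the ball multiplier is then bounded on $L^p(d\x)$. This contradicts Fefferman's theorem \cite{Fefferman}, so (b) is proved.

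Suppose next that \eqref{eq:LS} holds with $p>p_0$ and $s<\delta_\NN(p)$. Then Lemma \ref{lem:reduction} gives \eqref{eq:BR} for some $\delta<\delta_\NN(p)$, which contradicts (b). This proves (a).

Finally, \eqref{eq:Hankel} shows that $\mathcal E1(\x)=c_k\|\x\|^{1-\NN/2}J_{\NN/2-1}(\|\x\|)$. This function belongs to $L^p(dw)$ only if $p>p_0$, which is the necessity in (c).

\subsection{The restriction estimate}
The case $p=\infty$ of (c) is clear from $|E(\x,i\xi)|\leq1$. By interpolation, it suffices to treat a sequence of exponents decreasing to $p_0$. Take $p=p(q,a)$ as in Subsection \ref{sec:exponents}, now with $q>2N/(N-1)$ and $a>1$. Then $p\downarrow p_0$ as $q\downarrow2N/(N-1)$ and $a\downarrow1$. So we may assume $\gamma(p-2)<1$.

Let $\mathcal E_0$ be the operator in \eqref{eq:R0}, and write $\x=(x_1,\x')$. On each hemisphere $\pm\xi_1>0$ we have $dS=d\xi'/|\xi_1|$. So Plancherel's theorem gives
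\[
\sup_{x_1}\int|\mathcal E_0g(x_1,\x')|^2\,d\x'\leq C\int_{\mathbb S}|g|^2\frac{dS}{|\xi_1|}\leq C\int_{\mathbb S}|g|^2\frac{dS}{|\xi_1|^a}.
\]
As $a>1$, it follows by rotation that for each root $\alpha$,
\[
\mathcal E_0:L^2(\mathbb S,|\ip\alpha\xi|^{-a}dS)\to L^2\big((1+|\ip\alpha\x|)^{-a}\big).
\]
Let $h_1(\x)=\prod_{\alpha\in R_+}(1+|\ip\alpha\x|)^{k(\alpha)}$. Passing to geometric means, we see that $\mathcal E_0$ maps $L^2(\mathbb S,h^{-a/\gamma}dS)$ to $L^2(h_1^{-a/\gamma})$. Interpolating with \eqref{eq:R0} and using \eqref{eq:weight}, which also holds for $h_1$, we get
\begin{equation}\label{eq:Rw}
\|\mathcal E_0g\|_{L^p(h_1^{2-p})}\leq C\|g\|_{L^p(\mathbb S,\,h^{2-p}dS)} .
\end{equation}

We claim that $h_1$ may be replaced by $h$ in \eqref{eq:Rw}. The function $u=\mathcal E_0g$ satisfies $u=u*\phi$ for a fixed even Schwartz function $\phi$, so $|u|^p\leq C|u|^p*|\phi|$. By H\"older's inequality and $\gamma(p-2)<1$,
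\[
h^{2-p}*|\phi|\leq\prod_{\alpha\in R_+}\Big(|\ip\alpha\cdot|^{-\gamma(p-2)}*|\phi|\Big)^{k(\alpha)/\gamma}\leq Ch_1^{2-p}.
\]
The claim follows by Fubini's theorem.

Now let $g$ be bounded. For $0<\epsilon<1$ define $f_\epsilon\in L^2(dw)$ by $\mathcal Ff_\epsilon(r\xi)=\epsilon^{-1}\chi_{[1,1+\epsilon]}(r)g(\xi)$, where $r>0$ and $\xi\in\mathbb S$. Then $c_kf_\epsilon\to\mathcal Eg$ pointwise as $\epsilon\to0$, and
\[
\Theta f_\epsilon(\x)=\frac{(2\pi)^{-N/2}}\epsilon\int_1^{1+\epsilon}\mathcal E_0(hg)(r\x)\,r^{N-1+\gamma}\,dr .
\]
We apply Fatou's lemma and \eqref{eq:transplant}, then Minkowski's inequality, and finally \eqref{eq:Rw} with $h$ in place of $h_1$:
\begin{align*}
\|\mathcal Eg\|_{L^p(dw)}&\leq C\liminf_{\epsilon\to0}\|\Theta f_\epsilon\|_{L^p(h^{2-p})}\leq C'\|\mathcal E_0(hg)\|_{L^p(h^{2-p})}\\
&\leq C''\|hg\|_{L^p(\mathbb S,\,h^{2-p}dS)}=C''\|g\|_{L^p(\mathbb S,\,h^2dS)} .
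\end{align*}
Bounded functions are dense in $L^p(\mathbb S,h^2dS)$, so (c) is proved.\qed

\end{document}
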